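\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\def\mZ{{\mathbb Z}}
\def\mQ{{\mathbb Q}}
\def\mF{{\mathbb F}}
\def\mG{{\mathbb G}}
\def\mN{{\mathbb N}}
\def\CA{{\cal A}}
\def\CO{{\cal O}}
\def\CR{{\cal R}}
\def\sT{{\sf T}}
\def\sB{{\sf B}}
\def\Ig{{\rm Ig}}
\def\Ha{{\rm Ha}}
\def\ord{{\rm ord}}
\def\perf{{\rm perf}}
\def\et{{\rm et}}
\def\mult{{\rm mult}}
\def\Spec{{\rm Spec}\,}
\def\Spf{{\rm Spf}\,}
\def\GL{{\rm GL}}
\def\tY{{\widetilde Y}}
\def\tS{{\widetilde S}}
\def\tW{{\widetilde W}}
\def\beginProof#1{\par{\bf Proof} (of #1). }
\def\endProof{\hfill$\square$\par\smallskip}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}

\title{On purely inseparable points and the Mordell--Lang problem for the moduli
space of abelian varieties in positive characteristic}
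\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a subvariety of the moduli space $\CA$ of principally polarized abelian
varieties with level structure, over an algebraically closed field of characteristic
$p>0$. We show that if an ordinary isogeny class is dense in $X$, then the
normalization of $X$ is defined over $\bar\mF_p$. The isogenies may have any degree
and there is no hypothesis on monodromy. This is an analogue for $\CA$ of the ``full''
Mordell--Lang conjecture. It implies that on a generically ordinary, non-isotrivial
subvariety of $\CA$ over a global function field $K$, the integral points are not
dense, even over $K^\perf$. We also treat constant subvarieties: we show that the
closure of any set of ordinary integral $K^\perf$-points of $\CA$ is a finite union of
varieties, each obtained by adding a formal subtorus and some algebraic curves in
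Serre--Tate coordinates.
\end{abstract}

\section{Introduction}

Let $p$ be a prime number and let $k:=\bar\mF_p$. Fix $g\geqslant 1$ and an integer
$N\geqslant 3$ prime to $p$. Let $\CA$ be the moduli scheme over $k$ of principally
polarized abelian varieties of dimension $g$ with a symplectic level $N$ structure. We
write $A_x$ for the abelian variety attached to a point $x$, $\CA^\ord$ for the
ordinary locus and $\CA^*$ for the minimal compactification. Subvarieties are closed
and integral. If $X$ is a subvariety of $\CA$ or of $\CA^\ord$, possibly over a larger
field, then $X^*$ denotes its closure in $\CA^*$.

Let $S$ be a smooth, geometrically connected curve over a finite field
$\mF_q\subseteq k$ containing the $N$-th roots of unity. Let $K$ be its function field
and $K^\perf$ the perfection of $K$. We call $x\in\CA(K^\perf)$ an {\it $S$-integral
perfect point} if $A_x$ has good reduction above every closed point of $S$. The image
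of $x$ in the scheme $\CA$ is a closed point or the generic point of a curve.

We need one more definition. If $z\in\CA^\ord(k)$, the formal completion $\CA^{/z}$ is
a formal torus (see \cite{Katz}). An {\it algebraic branch} at $z$ is a morphism
$\Spf k[[t]]\to\CA^{/z}$ whose Zariski closure in $\CA$ is a curve. Given a formal
subtorus $\sT_0\subseteq\CA^{/z}$ and algebraic branches $c_1,\dots,c_r$ at $z$
($r\geqslant 0$), let $Z_j$ be the Zariski closure in $\CA$ of the sum
$$\sT_0+c_1+\dots+c_j\qquad(0\leqslant j\leqslant r).$$
We say that $Z_r$ is {\it special} if for $1\leqslant j\leqslant r$ we have
$\dim Z_j=\dim Z_{j-1}+1$ and there is a dominant morphism
$Z'_{j-1}\times C_j\to Z_j^*$, where $Z'_{j-1}$ is a finite cover of $Z_{j-1}^*$ and
$C_j$ is a curve.

Our main results are the following.

\begin{theor}
Let $\Omega\supseteq k$ be an algebraically closed field and let $A_0$ be an ordinary
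abelian variety over $\Omega$. Let $X$ be a subvariety of $\CA_\Omega$. Suppose that
the points $x\in X(\Omega)$ for which $A_x$ is isogenous to $A_0$ are Zariski dense in
$X$. Then the normalization of $X^*$ is isomorphic to the base change of a variety over
$k$.
\label{thA}
\end{theor}

The isogenies need not respect the polarizations and their degrees may be divisible by
$p$. The subvariety $X$ itself need not be defined over $k$: think of the locus of
products $E_0\times E$, where $E_0$ is a fixed elliptic curve with transcendental
$j$-invariant.

Theorem \ref{thA} says nothing about subvarieties that are already defined over $k$.
For these we have

\begin{theor}
Let $\Xi$ be any set of ordinary $S$-integral perfect points of $\CA$. Then every
irreducible component of the Zariski closure of $\Xi$ in the $k$-scheme $\CA$ is
special.
\label{thB}
\end{theor}

The curves $c_j$ cannot be dispensed with. If $A$ is the abelian variety at the generic
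point of a generically ordinary curve $C$, then the products
$A^{(q^a)}\times A^{(q^b)}$, $a,b\in\mZ$, are dense in the image of $C\times C$. The
subtorus allows for partial Frobenius isogenies, such as those of Hilbert modular
varieties.

\begin{cor}
Let $X$ be a geometrically integral subvariety of $\CA_K$ which meets the ordinary
locus. Suppose that the normalization of $X^*_{\bar K}$ is not defined over $k$. Then
\begin{itemize}
\item[\rm (a)] the $S$-integral perfect points of $X$ are not Zariski dense;
\item[\rm (b)] if $X$ is proper, then $X(K^\perf)$ is not Zariski dense.
\end{itemize}
\label{corC}
\end{cor}

These are statements of Lang--Vojta and Bombieri--Lang type. Here are two further
consequences.

\begin{prop}
Let $X\subseteq\CA_\Omega$ be a curve whose smooth projective model is not defined over
$k$. Then $X$ meets every ordinary isogeny class in a finite set.
\label{appl1}
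\end{prop}

\beginProof{Proposition \ref{appl1}} An infinite subset of $X$ is dense, so this
follows from Theorem \ref{thA}.\endProof

\begin{prop}
Let $W\subseteq\CA$ be a closed subset containing no special subvariety of dimension
$\geqslant 2$. Then the ordinary $S$-integral perfect points of $W$ lie in a closed
subset of $W$ of dimension $\leqslant 1$.
\label{appl2}
\end{prop}

\beginProof{Proposition \ref{appl2}} Apply Theorem \ref{thB} to the set of all these
points.\endProof

Our starting point is R\"ossler's article \cite{Rossler}. He proves that $A(K^\perf)$
is finitely generated modulo the trace when $A$ is ordinary and has a fibre of $p$-rank
$0$. With Hrushovski's theorem \cite{Hrushovski}, this gives a case of the full
Mordell--Lang conjecture of \cite{AV}. Finite generation does not hold in general (see
\cite{Ambrosi}). We do not look for a substitute for it on $\CA$. Instead we use the
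fact that the Serre--Tate parameters of a whole isogeny class lie in a
finite-dimensional $\mQ_p$-vector space.

For curves of genus $\geqslant 2$, perfect points were treated by Kim \cite{Kim}.
Theorem \ref{thB} is modelled on the $F$-sets of Moosa and Scanlon \cite{MS}. Bakker,
Shankar and Tsimerman \cite{BST} show that $\CA(S)$ is finite up to $p$-power isogeny;
Theorem \ref{thB} describes what these isogeny classes sweep out in the ordinary case.
In characteristic $0$, closures of subsets of isogeny classes are the subject of the
Andr\'e--Pink--Zannier conjecture (see \cite{RY}). In characteristic $p$, the closest
earlier work we know is that of Lam and Shankar \cite{LS}. They prove an analogue of
that conjecture for prime-to-$p$ Hecke orbits of ordinary points with big monodromy.

Our results have two limitations. We prove nothing about non-ordinary isogeny classes.
We also do not show that the closure $Z_0$ of a formal subtorus is the reduction of a
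Shimura variety; that is the subject of conjectures of Chai and Jiang (see
\cite{Jiang}), which we do not use.

\section{Proof of \ref{thA}, \ref{thB} \& \ref{corC}}

\subsection{Translations on the Igusa tower}
\label{prelim}

Let $\Ig\to\CA^\ord$ be the profinite \'etale $\GL_g(\mZ_p)$-torsor which trivializes
the \'etale part of the $p$-divisible group. Thanks to the polarization, a point
$\xi\in\Ig(R)$ presents this group as an extension of $(\mQ_p/\mZ_p)^g$ by
$\mu_{p^\infty}^g$. Let $\sB$ be the module of symmetric bilinear forms on $\mZ_p^g$
and let $\sT:=\sB\otimes\widehat\mG_m$. We write $\sT$ additively.

A point $\tau\in\sT(R)$ which vanishes modulo a nilpotent ideal defines a self-dual
Kummer extension, split modulo that ideal. We add it to the extension given by $\xi$
and apply the Serre--Tate theorem \cite[1.2.1]{Katz}. This gives a point
$\tau\cdot\xi\in\Ig(R)$, and so an action of $\sT$ on $\Ig$. This action is known; see
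\cite[\S4]{CS} and \cite{Howe}. It satisfies
$m(\tau\cdot\xi)=(m\tau)\cdot(m\xi)$ for $m\in\GL_g(\mZ_p)$. If $\xi$ is a geometric
point, then $\tau\cdot\xi$ is the deformation of $\xi$ with Serre--Tate parameter
$\tau$ (see \cite[2.1]{Katz}).

A {\it chart} is the inverse image $\Spec\CO\subseteq\Ig$ of an affine open
$U\subseteq\CA^\ord$. If $\zeta$ is a system of coordinates on $\sT$, the action on a
chart has the form
\begin{equation}
f(\tau\cdot\xi)=\sum_\nu(\partial_\nu f)(\xi)\,\zeta(\tau)^\nu,
\qquad f,\ \partial_\nu f\in\CO,\quad\partial_0f=f.
\label{taylor}
\end{equation}

Let $\Lambda:=\bigcup_a k[[t^{1/p^a}]]$. Let $\mathfrak m$ be its maximal ideal, $L$
its fraction field and $v$ the valuation with $v(t)=1$. Likewise let
$\CO_t:=\bigcup_a\CO[[t^{1/p^a}]]$. For $w\in\sT(\Lambda)$ and $f\in\CO_t$, formula
(\ref{taylor}) gives an element $f^w\in\CO_t$ with $f^w(\xi)=f(w\cdot\xi)$. An element
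of $\CO_t$ {\it vanishes} on a subset of $\Ig$ if all its coefficients do.

A {\it subvariety} of $\Ig$ is an integral closed subscheme $\tY$. Its image $Y$ is a
subvariety of $\CA^\ord$ of the same dimension, and $\tY$ is an irreducible component
of the inverse image of $Y$. The stabilizer $M(\tY)$ of $\tY$ in $\GL_g(\mZ_p)$ is the
Galois group of $k(\tY)|k(Y)$. Let $\eta$ be a geometric generic point of $\tY$. For
$w\in\sT(\Lambda)$, we can take the closure of $w\cdot\eta$ over $k$ or over $L$:
\begin{itemize}
\item $\langle w\cdot\tY\rangle$ is the subvariety of $\Ig$ cut out by those $f\in\CO$
for which $f^w$ vanishes on $\tY$;
\item $[w\cdot\tY]$ is the subvariety of $\CA_L$ cut out on $U_L$ by those
$f\in\CO(U)\otimes_k\Lambda$ for which $f^w$ vanishes on $\tY$.
\end{itemize}
Setting $t=0$, we see that $\langle w\cdot\tY\rangle$ contains $\tY$ and that the
reduction of $[w\cdot\tY]$ contains $Y$. In particular
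\begin{equation}
\dim[w\cdot\tY]\geqslant\dim Y.
\label{dimeq}
\end{equation}
For a subtorus $\sT'\subseteq\sT$ we define $\langle\sT'\cdot\tY\rangle$ in the same
way, using the universal point of $\sT'$. By (\ref{taylor}), iterating the operations
$\langle\ \rangle$ amounts to translating by a sum, with separate variables for each
term, and then taking the closure. So these operations commute.

The $\tau$ with $\tau\cdot\tY\subseteq\tY$ form a closed formal subscheme of $\sT$
stable under addition. It is a subgroup, because points of $\sT$ over Artin rings are
torsion. Its reduced subscheme is therefore a subtorus $\sT(\tY)$, which is stable
under $M(\tY)$. A point $w\in\sT(\Lambda)$ lies in $\sT(\tY)$ if and only if
$w\cdot\eta$ lies in $\tY$.

Now fix a point $x_0\in\CA^\ord(\mF_q[[t]])$. Lift it to a point $u_0\cdot y_0$, with
$y_0\in\Ig(k)$ and $u_0\in\sT(k[[t]])$. The group $1+\mathfrak m$ is a $\mQ_p$-vector
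space. Let $\Gamma$ be the subspace spanned by the entries of $u_0$ and let
$$V:=\sB\otimes_{\mZ_p}\Gamma\subseteq\sT(\Lambda).$$
This is a finite-dimensional $\mQ_p$-vector space, stable under $\GL_g(\mZ_p)$. For
$u\in V$, let $v(u)$ be the smallest valuation of a coordinate in $\zeta(u)$. Since
$v(pu)=p\,v(u)$, the function $1/v$ is an ultrametric norm on $V$. Thus the $t$-adic
topology of $V$ is its $p$-adic topology, and the sets $\{v\geqslant c\}$, $c>0$, are
compact.

Let $\sigma$ raise the coefficients of a series to the $q$-th power. It fixes $x_0$, so
$\sigma u_0\in\GL_g(\mZ_p)u_0$ and $\sigma\Gamma=\Gamma$. Hence the substitution
$$\varphi(u)(t):=u(t^q),$$
which equals $q\,\sigma^{-1}$, is an automorphism of $\Gamma$ and of $V$. We have
$v(\varphi u)=q\,v(u)$.

\begin{lemma}
Let $x\in\CA(\bar L)$ and suppose that $A_x$ is isogenous to $A_{x_0}$. Then $x$ is the
image of $u\cdot y$ for some $u\in V$ and $y\in\Ig(k)$.
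\label{isog}
\end{lemma}

\beginProof{Lemma \ref{isog}} The point $x$ and an isogeny $\psi:A_{x_0}\to A_x$ are
defined over a finite extension of $k((t))$. Over this extension $A_x$ has good
ordinary reduction, so $x$ is the image of a point $u\cdot y$, where $u$ is its
Serre--Tate parameter. By \cite[2.1\,(4)]{Katz}, we have
$u(\psi a,b)=u_0(a,\psi^\vee b)$ for $a,b$ in the Tate modules of the reductions. The
image of $\psi$ on Tate modules has finite index, so the entries of $u$ lie in
$\Gamma$.\endProof

\subsection{Proof of Theorem \ref{thA}}

The proof has three steps. We first show that $X$ is the closure of a formal translate
of a variety over $k$. We then make the translation invariant under monodromy. Finally
we show that invariant translations are algebraic. In the first two steps we use
Frobenius to rescale small points of a formal group. This idea comes from Ziegler's
proof of the Mordell--Lang theorem \cite{Ziegler}. The device of treating $t$ and
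$t^{q^m}$ as independent variables appears in the work of Chai \cite{Chai}.

\begin{prop}
Let $\Xi\subseteq\CA(\bar L)$ be a set of points isogenous to $x_0$.
\begin{itemize}
\item[\rm (a)] If $\Xi$ is dense in a subvariety $X$ of $\CA_L$, then
$X=[\gamma\cdot\tY]$ for some $\gamma\in V$ and some subvariety $\tY$ of $\Ig$.
\item[\rm (b)] Suppose that the image of $\Xi$ is dense in a subvariety $Z$ of $\CA$
and that the points of $\Xi$ have only finitely many reductions modulo $\mathfrak m$.
Then $Z\cap\CA^\ord$ is the image of
$\langle w_r\cdots\langle w_1\cdot y\rangle\cdots\rangle$ for some $y\in\Ig(k)$ and
$w_1,\dots,w_r\in V$.
\end{itemize}
\label{formalML}
\end{prop}

We first set up the proof. Index $\Xi$ by a set $I$. Choose an ultrafilter on $I$ such
that each proper closed subset of $X$ (resp.\ $Z$) is avoided for almost all $i$.
Limits, the symbols $O(\ )$ and $o(\ )$, and the words ``almost all'' refer to this
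ultrafilter. We discard negligible sets of indices without comment.

Let $Y_0\subseteq\CA^\ord$ be the smallest closed subset containing almost all the
reductions of our points. It is irreducible. Choose a subvariety $\tY_0$ above it and a
chart $\Spec\CO$ meeting $\tY_0$. By Lemma \ref{isog}, we may lift our points to
$x_i=u_i\cdot y_i$, with $u_i\in V$ and $y_i\in\tY_0(k)$. For a subvariety
$\tY\supseteq\tY_0$, put
$$\delta_i(\tY):=\max\{v(b)\ |\ b\in V,\ (-b)\cdot x_i\in\tY(\Lambda)\}\in(0,\infty].$$
The maximum exists, because these $b$ form a non-empty closed subset of $V$.

Let $\CR$ be $\CO$ or $\CO_t$. We say that $\tY$ is {\it $\CR$-adapted with scale
$(\epsilon_i)$} if the $\epsilon_i\geqslant 0$ are real numbers such that
$\epsilon_i/\delta_i(\tY)\to0$ and
$$v(f(x_i))=O(\epsilon_i)\quad\text{for each $f\in\CR$ which does not vanish on $\tY$.}$$
For example $\tY_0$ is $\CO$-adapted with scale $0$, because a proper closed subset of
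$\tY_0$ maps to a proper closed subset of $Y_0$.

\begin{lemma}
Suppose that $\tY$ is $\CR$-adapted and that $\delta_i:=\delta_i(\tY)$ is finite for
almost all $i$. Then there is $c\in V$ such that $\tY':=\langle c\cdot\tY\rangle$ is
strictly larger than $\tY$ and is $\CR$-adapted with scale $(\delta_i)$.
\label{step}
\end{lemma}

\beginProof{Lemma \ref{step}} Write $x_i=b_i\cdot x_i'$ with $x_i'\in\tY(\Lambda)$ and
$v(b_i)=\delta_i$. Choose $m_i\in\mZ$ with $q^{m_i}\leqslant\delta_i<q^{m_i+1}$. The
vectors $c_i:=\varphi^{-m_i}b_i$ lie in a compact set, so they have a limit $c\in V$.
The point $x_i'':=c(t^{q^{m_i}})\cdot x_i'$ lies in $\tY'(\Lambda)$. Furthermore
\begin{equation}
x_i=\varphi^{m_i}(c_i-c)\cdot x_i''\quad\text{and}\quad
v(\varphi^{m_i}(c_i-c))/\delta_i\to\infty.
\label{closer}
\end{equation}
Hence $\delta_i/\delta_i(\tY')\to0$. In particular $\tY'\ne\tY$.

Let $f\in\CR$ be an element which does not vanish on $\tY'$. With a new variable $t'$,
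expand
$$f(c(t')\cdot\xi)=\sum_{n\in p^{-a}\mN}f_n(\xi)\,t'^{\,n},\qquad f_n\in\CR.$$
Let $n$ be the least exponent for which $f_n$ does not vanish on $\tY$. We have
$v(f_n(x_i))=o(\delta_i)$ and $v(f_n(x_i)-f_n(x_i'))\geqslant\delta_i$, so
$v(f_n(x_i'))=o(\delta_i)$. Now put $\xi=x_i'$ and $t'=t^{q^{m_i}}$. The terms before
the $n$-th vanish and the terms after it have valuation at least $(n+p^{-a})q^{m_i}$.
Therefore $v(f(x_i''))=nq^{m_i}+o(\delta_i)$. By (\ref{closer}), $f(x_i)$ has the same
valuation, which is $O(\delta_i)$.\endProof

\beginProof{Proposition \ref{formalML}} Each use of Lemma \ref{step} raises the
dimension, so the lemma can be used only finitely many times in succession.

In case (b), $\tY_0$ is a point $y$. We use the lemma with $\CR=\CO$ until we reach a
subvariety $\tY$ with $\delta_i(\tY)=\infty$. Then $f\in\CO$ vanishes at almost all
$x_i$ if and only if it vanishes on $\tY$. This proves (b).

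In case (a), we use the lemma with $\CR=\CO$ only as long as $\delta_i\to0$. We reach a
subvariety $\tY$ which is $\CO$-adapted with a scale tending to $0$, and for which
$\lim\delta_i(\tY)>0$. Choose vectors $b_i$ realizing $\delta_i(\tY)$. They lie in a
compact set; let $\gamma$ be their limit and put $x_i^\flat:=(-\gamma)\cdot x_i$. For
the family $(x_i^\flat)$, the numbers $\delta_i(\tY)$ tend to $\infty$.

We claim that for this new family $\tY$ is $\CO_t$-adapted with scale $1$. Let
$f=\sum f_nt^n\in\CO_t$ and let $f_n$ be the first coefficient which does not vanish on
$\tY$. We know that $v(f_n(x_i))\to0$. Since $v(\gamma)>0$, we also have
$v(f_n(x_i^\flat))\to0$. The valuations of the earlier coefficients at $x_i^\flat$ tend
to $\infty$. Hence $v(f(x_i^\flat))\to n$, which proves the claim.

We now apply the lemma to $(x_i^\flat)$ with $\CR=\CO_t$, enlarging $\tY$ until
$\delta_i(\tY)=\infty$. An element $f\in\CO(U)\otimes\Lambda$ vanishes on $X$ if and
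only if $f(x_i)=f^\gamma(x_i^\flat)$ is zero for almost all $i$. This now holds if and
only if $f^\gamma$ vanishes on $\tY$. So $X=[\gamma\cdot\tY]$.\endProof

The second step rests on a theorem of D'Addezio \cite[Th.\ 1.1.2]{DAddezio}: {\it if
$f$ is an abelian scheme with constant slopes over a smooth variety over a finite
field, then the lisse sheaf $R^1f_*\mQ_p$ is semisimple.} Apply it to the smooth locus
of $Y$. The group $M(\tY)$ is normal in the arithmetic monodromy group, so it acts
semisimply on $\mQ_p^g$, and hence on $\sB\otimes\mQ_p$.

For each $\tY$ we can therefore choose an $M(\tY)$-stable complement
$\sB'\subseteq\sB\otimes\mQ_p$ to the span of the cocharacters of $\sT(\tY)$. We get a
decomposition
$$V=H(\tY)\oplus V'(\tY),\qquad H(\tY):=V\cap\sT(\tY)(\Lambda),\quad
V'(\tY):=\sB'\otimes\Gamma,$$
which is stable under $M(\tY)$ and $\varphi^{\pm1}$. Adding an element of $H(\tY)$ to
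$w$ changes neither $[w\cdot\tY]$ nor $\langle w\cdot\tY\rangle$.

\begin{prop}
Let $w\in V$ and $X=[w\cdot\tY]$. Suppose that $\tY$ is maximal among the subvarieties
of $\Ig$ with this property. Let $\gamma$ be the component of $w$ in $V'(\tY)$. Then
the stabilizer of $\gamma$ in $M(\tY)$ is open.
\label{invariance}
\end{prop}

\beginProof{Proposition \ref{invariance}} If not, there is a sequence $m_i\to1$ in
$M(\tY)$ such that $b_i:=m_i\gamma-\gamma\ne0$. We have $b_i\in V'(\tY)$ and
$b_i\to0$. Passing to a subsequence, we find integers $n_i\to\infty$ such that
$\varphi^{-n_i}b_i$ converges to a non-zero vector $c\in V'(\tY)$.

Let $f\in\CO(U)\otimes\Lambda$ vanish on $X$ and put
$$G(t,t'):=f\big((w(t)+c(t'))\cdot\eta\big).$$
Write $w=\gamma+h$. The point $(w+b_i)\cdot\eta=(m_i\gamma)\cdot(h\cdot\eta)$ has the
same image in $\CA$ as $\gamma\cdot m_i^{-1}(h\cdot\eta)$. Since $m_i^{-1}(h\cdot\eta)$
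lies in $\tY$ and $X=[\gamma\cdot\tY]$, the function $f$ vanishes at this point. Hence
$$q^{-n_i}\,v\big(G(t,t^{q^{n_i}})\big)\geqslant v(\varphi^{-n_i}b_i-c)\to\infty.$$
If $G$ had a non-zero lowest term $G_n(t)\,t'^{\,n}$, the left side would tend to $n$.
So $G=0$. This means that $[w\cdot\langle c\cdot\tY\rangle]=X$. By maximality
$\langle c\cdot\tY\rangle=\tY$, so $c\in H(\tY)$. This is a contradiction.\endProof

We turn to the third step. The difficulty is that translations are defined only on the
ordinary locus, and the functions $\partial_\nu f$ in general have poles of unbounded
order outside it. The next two lemmas show that invariant translations do not create
such poles. In both of them, $R=\kappa[[\varpi]]$ with $\kappa\supseteq k$
algebraically closed, and $F$ is the fraction field of $R$.

\begin{lemma}
Let $G$ be a principally quasi-polarized $p$-divisible group over $R$ with ordinary
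generic fibre, and let $G^\et$ be its maximal \'etale quotient over $R$. Then every
Galois-invariant symmetric bilinear form $\beta$ on $T:=T_pG(\bar F)$ factors through
$T_pG^\et$.
\label{factor}
\end{lemma}

\beginProof{Lemma \ref{factor}} Let $(D,\phi)$ be the contravariant Dieudonn\'e crystal
of $G$. Over $F$, it is an extension whose subobject is the unit-root crystal attached
to $T^\vee$. The quotient is the unit-root crystal attached to $T$, with its Frobenius
multiplied by $p$. Mapping the quotient to the subobject by $\beta:T\to T^\vee$, we
obtain a morphism of $F$-crystals
$$n_\beta:(D,\phi)_F\to(D,p\phi)_F.$$
By de Jong's theorem \cite[Th.\ 1.1]{deJong}, restriction from $R$ to $F$ is fully
faithful on non-degenerate $F$-crystals. So $n_\beta$ extends over $R$.

Let $G^\mult\subseteq G$ be the dual of $G^\et$, and let $D'\subseteq D$ be the crystal
of $G/G^\mult$. At the closed point, the slopes of $(D',\phi)$ are $<1$ and those of
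$(D,p\phi)$ are $\geqslant1$. Thus $n_\beta|_{D'}$ vanishes at the closed point. It is
a horizontal map of free $W(\kappa)[[\varpi]]$-modules, so it vanishes identically.
Finally, the image of $D'_F$ in the crystal attached to $T$ is the crystal attached to
$\ker(T\to T_pG^\et)$. So $\beta$ kills this kernel.\endProof

A point $x\in\CA(F)$ has semiabelian reduction, because $N\geqslant3$. We write
$\Ha(x)\subseteq R$ for the ideal generated by the Hasse invariant of its semiabelian
model.

\begin{lemma}
Let $x\in\CA^\ord(F)$ and let $\xi\in\Ig(\bar F)$ lie above $x$. Let
$\gamma\in\sT(k[[t]])$ be fixed by the resulting image of the Galois group of $F$ in
$\GL_g(\mZ_p)$. Then there is a semiabelian scheme $A'$ over $R[[t]]$ such that
\begin{itemize}
\item[\rm (a)] over $R[[t]][1/\varpi]$, it comes from a point of $\CA$, whose base
change to $\bar F[[t]]$ is the image of $\gamma\cdot\xi$;
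\item[\rm (b)] its Hasse invariant generates $\Ha(x)R[[t]]$;
\item[\rm (c)] its toric rank along $\varpi=0$ is that of the reduction of $A_x$.
\end{itemize}
\label{local}
\end{lemma}

\beginProof{Lemma \ref{local}} We use the following two results.
\begin{itemize}
\item[(1)] Over $R_1=R$ or $R[[t]]$, Mumford's construction is an equivalence between
principally polarized abelian schemes over $R_1[1/\varpi]$, with semiabelian
degeneration of constant toric rank along $\varpi=0$, and principally polarized
degeneration data. Such a datum is a polarized $1$-motive $Q=[P\to\widetilde A]$ over
$R_1[1/\varpi]$, satisfying a positivity condition, where $\widetilde A$ is an
extension of an abelian scheme by a torus over $R_1$. The construction commutes with
setting $t=0$. The abelian scheme and $Q$ have the same torsion group schemes. The
semiabelian model and $\widetilde A$ have the same $\varpi$-adic completion. See
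\cite[III, \S\S5--7]{FC} and \cite[\S1]{MP}.
\item[(2)] Over an Artin local ring with perfect residue field of characteristic $p$,
deforming a $1$-motive is equivalent to deforming its $p$-divisible group, and likewise
for morphisms. See \cite{BM}.
\end{itemize}
Let $Q$ be the datum of $A_x$. Its periods form a symmetric trivialization $\tau$ over
$F$ of a biextension of $P\times P$ which is defined over $R$. Write
$\tau=\tau_0\varpi^b$, where $b$ is a positive definite form on $P$ and $\tau_0$ is a
trivialization over $R$. Then $\tau_0$ defines a principally polarized $1$-motive $Q_0$
over $R$. Let $G:=Q_0[p^\infty]$. We obtain $A_x[p^\infty]$ from $G_F$ by adding the
Kummer extension of $\varpi^b$. That extension splits over $F^\perf$, so
$T_pA_x(\bar F)=T_pG(\bar F)$ as Galois modules.

Write $\gamma=\sum\beta_j\otimes\gamma_j$, where the $\gamma_j\in1+t\,k[[t]]$ are
independent over $\mZ_p$. The forms $\beta_j$ are Galois-invariant. By Lemma
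\ref{factor}, they factor through $T_pG^\et$. So $\gamma$ defines a self-dual Kummer
extension of $G^\et$ by $G^\mult$ over $R[[t]]$. Push it out to the connected part
$G^0$ of $G$ and add it to
$$0\to G^0\to G\to G^\et\to0.$$
This gives a principally quasi-polarized deformation $G'$ of $G$ over $R[[t]]$, whose
connected part is $G^0_{R[[t]]}$.

By (2) and Grothendieck's existence theorem, $G'$ comes from a principally polarized
$1$-motive $Q_0'$ over $R[[t]]$ which deforms $Q_0$. Multiply the periods of $Q_0'$ by
$\varpi^b$ and apply (1). We obtain a semiabelian scheme $A'$ which satisfies (c). It
satisfies (b), because the Hasse invariants of $A'$ and of the model of $A_x$ are both
that of $G^0$.

The groups $A_x[N]$ and $Q_0'[N]$ are constant. Hence $N$ divides $b$ and the level
structure extends to $A'$ over $R[[t]][1/\varpi]$. Finally, over $\bar F[[t]]$ the
group $A'[p^\infty]$ is the sum of the constant group $A_x[p^\infty]$ and the Kummer
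extension of $\gamma$. This proves (a).\endProof

Let $\omega$ be the Hodge line bundle. Fix a positive multiple $e$ of $p-1$ such that
$\omega^e$ is very ample on $\CA^*$. For a discrete valuation ring whose generic point
maps to $\CA$, the pull-back of $\omega^e$ is the $e$-th power of the Hodge line bundle
of the semiabelian model (see \cite[V.2]{FC}). Given a morphism to $\CA^*$, we call a
prime divisor of its source a {\it boundary divisor} if it is mapped into
$\CA^*\backslash\CA$.

\begin{prop}
Let $\gamma\in V'(\tY)$ and suppose that its stabilizer $M_\gamma$ in $M(\tY)$ is open.
Let $\pi:Y_1\to Y^*$ be the normalization of $Y^*$ in $k(\tY)^{M_\gamma}$. Then there
is a finite morphism $\Phi:Y_{1,L}\to\CA^*_L$ such that
\begin{itemize}
\item[\rm (a)] for each geometric point $\xi$ of $\tY$, the image of $\gamma\cdot\xi$
is $\Phi(a)$ for a geometric point $a$ of $Y_1$ lying above the image of $\xi$;
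\item[\rm (b)] $\Phi$ is the normalization of $[\gamma\cdot\tY]^*$;
\item[\rm (c)] $\Phi^*\omega^e\simeq\pi_L^*\omega^e$, and $\Phi$ and $\pi_L$ have the
same boundary divisors.
\end{itemize}
\label{algebraic}
\end{prop}

\beginProof{Proposition \ref{algebraic}} Renaming a root of $t$, we may assume that
$\gamma\in\sT(k[[t]])$. Choose a basis $f_0,\dots,f_l$ of $H^0(\CA^*,\omega^e)$ in which
$f_0$ is a power of the Hasse invariant. On $\tY$, expand
$$(f_j/f_0)^\gamma=\sum_nF_{j,n}t^n.$$
The functions $F_{j,n}$ are invariant under $M_\gamma$, so they lie in $k(Y_1)$.

Let $E$ be a prime divisor of $Y_1$. Let $R$ be the completed local ring at its generic
point, with the residue field replaced by an algebraic closure. Lemma \ref{local}
applies to $R$. The value of $f_j$ on $A'$ is regular over $R[[t]]$. By (a) and (b) of
that lemma, we get
$$\sum_nF_{j,n}t^n\in\varpi^{-\ord_E(\pi^*f_0)}R[[t]].$$
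As $Y_1$ is normal, every $F_{j,n}\,\pi^*f_0$ lies in the finite-dimensional space
$H^0(Y_1,\pi^*\omega^e)$. Hence
$$s_j:=\sum_nF_{j,n}\,\pi^*f_0\ t^n\in H^0(Y_1,\pi^*\omega^e)\otimes_kk[[t]].$$
Modulo $t$ these sections are the $\pi^*f_j$. By properness they have no common zero,
so they define a morphism from $Y_1\times\Spec k[[t]]$ to projective space. It is
finite because $\pi^*\omega^e$ is ample. Let $\Phi$ be its generic fibre. Lifting $\xi$
to the normalization of $\tY$, which maps to $Y_1$, we obtain (a). Taking $\xi=\eta$,
we see that the image of $\Phi$ is $[\gamma\cdot\tY]^*$.

For (b), we must show that $\Phi$ is birational onto its image. It is generically
unramified, because its reduction $\pi$ is. So it suffices to show that it is
generically injective. Let $\eta\in\tY(\kappa)$ be a geometric generic point, with
image $a$ in $Y_1$. Let $\Lambda'$ be the valuation ring of a finite extension of
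$\kappa((t))$, and let $a'\in Y_1(\Lambda')$ satisfy $\Phi(a')=\Phi(a)$. The reduction
of $a'$ lies above the generic point of $Y$, so $a'$ lifts to $\eta'\in\tY(\Lambda')$.
The points $\gamma\cdot\eta$ and $\gamma\cdot\eta'$ have the same image in $\CA$. Hence
$$\gamma\cdot\eta=(m\gamma)\cdot(m\eta')\quad\text{for some }m\in\GL_g(\mZ_p).$$
Reducing modulo the maximal ideal, we find that $m\in M(\tY)$. Thus
$(\gamma-m\gamma)\cdot\eta=m\eta'$ lies in $\tY$, and so
$\gamma-m\gamma\in H(\tY)\cap V'(\tY)=0$. Therefore $m\in M_\gamma$ and $\eta=m\eta'$,
which gives $a=a'$.

The first part of (c) holds by construction. By Lemma \ref{local}\,(c), a boundary
divisor of $\pi_L$ is a boundary divisor of $\Phi$. Conversely, let $E'$ be a boundary
divisor of $\Phi$. Its closure in $Y_1\times\Spec k[[t]]$ contains $E\times\{0\}$ for
some prime divisor $E$ of $Y_1$. The ring $R[[t]]$ attached to $E$ is faithfully flat
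over the local ring of $E\times\{0\}$. By Lemma \ref{local}\,(a), the complement of
$\varpi=0$ in its spectrum is mapped into $\CA$. So $E'=E_L$, and $E$ is a boundary
divisor of $\pi$.\endProof

We can now prove Theorem \ref{thA}. We may assume that $A_0=A_{x_0}$ for some
$x_0\in\CA(\Omega)$. Let $K_0$ be a finitely generated field over which $x_0$ is
defined. An ordinary abelian variety over an algebraically closed field has finitely
many subgroup schemes of each order, and acquires no new ones over a larger field. So
all the points isogenous to $x_0$ are defined over $\bar K_0$, and so is $X$. We may
thus assume that $\Omega=\bar K_0$.

Spread $x_0$ out to a morphism from a smooth variety to $\CA^\ord$. Extending the
constants, we may assume that this variety is geometrically connected over $\mF_q$ and
has a rational point. Send local parameters at that point to algebraically independent
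elements of $t\,\mF_q[[t]]$. This gives a $k$-embedding $\Omega\subseteq\bar L$ for
which $x_0\in\CA^\ord(\mF_q[[t]])$.

By Lemma \ref{isog}, $X_{\bar L}$ is defined over $L$. By Proposition
\ref{formalML}\,(a), it is of the form $[w\cdot\tY]$, and we may take $\tY$ maximal. By
Propositions \ref{invariance} and \ref{algebraic}, the normalization of $X^*_{\bar L}$
is $Y_{1,\bar L}$, where $Y_1$ is a variety over $k$. Two varieties over $\Omega$ which
become isomorphic over $\bar L$ are isomorphic over $\Omega$. This proves the theorem.

\subsection{Proof of Theorem \ref{thB}}
\label{proofB}

The $S$-integral perfect points of $\CA$ lie in finitely many isogeny classes. Indeed,
each of them is isogenous to a Frobenius twist which is defined over $K$, and there are
finitely many isogeny classes of abelian schemes of dimension $g$ over $S$. This last
fact is classical; see \cite{BST} for a stronger statement.

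Let $Z$ be a component of the closure of $\Xi$. We may replace $\Xi$ by a subset which
is dense in $Z$ and lies in the isogeny class of one point $x_0$. Replace $K$ by a
finite extension and shrink $S$. We may then assume that $S$ is affine, that $x_0$ is a
morphism $S\to\CA^\ord$, and that $S$ has an \'etale coordinate $t$ whose only zero is
a rational point $s_0$. This embeds $K$ in $\mF_q((t))$, and we use the notation of
\ref{prelim}. We view $\bar K$ as a subfield of $\bar L$, and $S$ as a curve over $k$.

The reductions of the points of $\Xi$ lie in the finite set $\CA(\mF_q)$. So
Proposition \ref{formalML}\,(b) presents $Z$ as the closure of a sum of formal curves.
Our task is to replace these by a subtorus and algebraic curves.

\begin{lemma}
Let $Y_1$ be a normal projective variety over $k$ and let $\pi:Y_1\to\CA^*$ be a finite
morphism whose image meets $\CA^\ord$. The algebraic group of automorphisms of $Y_1$
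which preserve the class of $\pi^*\omega^e$ and the union of the boundary divisors is
finite.
\label{aut}
\end{lemma}

\beginProof{Lemma \ref{aut}} This group is linear, because $\pi^*\omega^e$ is ample.
Suppose that it is infinite. Then it contains $\mG_a$ or $\mG_m$. It preserves the
complement $Y_1^\circ$ of the boundary divisors in the smooth locus. A general orbit
therefore gives a non-constant morphism $\mG_m\to Y_1^\circ$ whose generic point maps
to $\CA^\ord$. Let $A$ be the resulting abelian variety over $k(\mG_m)$.

Let $\ell\ne p$ be a prime. By purity, the $\ell$-adic Tate module extends to a local
system on $Y_1^\circ$. So $T_\ell A$ is unramified on $\mG_m$. By semiabelian
reduction, the inertia at $0$ and $\infty$ is unipotent, and hence tame. Thus the
geometric monodromy group is topologically generated by one unipotent element. It acts
semisimply by \cite[3.4.1\,(iii)]{Deligne}, so it is trivial.

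Hence $A$ extends to an abelian scheme over ${\bf P}^1$, and its Tate module comes from
a finite field of definition. All the closed fibres therefore have the same Newton
polygon, so they are all ordinary. The Hasse invariant then trivializes a power of
$\omega$ on ${\bf P}^1$. This contradicts the ampleness of $\omega$.\endProof

\begin{prop}
Let $\tY$ be a subvariety of $\Ig$ and let $w\in V$. There are a subtorus
$\sT_1\subseteq\sT$ and a vector $\gamma\in V$ such that, with
$\tY':=\langle\sT_1\cdot\tY\rangle$,
\begin{itemize}
\item[\rm (a)] $\langle w\cdot\tY\rangle=\langle\gamma\cdot\tY'\rangle$;
\item[\rm (b)] Proposition \ref{algebraic} applies to $\gamma$ and $\tY'$, and the
resulting morphism $\Phi$ is defined over $\bar K$.
\end{itemize}
\label{curve}
\end{prop}

\beginProof{Proposition \ref{curve}} Replacing $w$ by $\varphi^mw$ does not change
$\langle w\cdot\tY\rangle$. For large $m$, the entries of $\varphi^mw$ lie in the
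$\mZ_p$-span of those of $u_0$. So we may assume that $w=j(u_0)$ for an endomorphism
$j$ of $\sT$.

Let $\tS:=S\times_{\CA}\Ig$, let $\tilde x_0:\tS\to\Ig$ be the projection and let
$\tilde s_0:=(s_0,y_0)$. For a point $s$ of $\tS$, write $s+\varepsilon$ for its
deformation along which $t$ increases by $\varepsilon$. The action of $\sT$ identifies
$\Ig\times\sT$ with the formal neighbourhood of $\Ig$ in $\Ig\times\CA$, because both
are formally smooth over $\Ig$ and this holds on fibres. So there is a point
$\theta\in\sT(\CO(\tS)[[\varepsilon]])$ with
$$\tilde x_0(s+\varepsilon)=\theta(s,\varepsilon)\cdot\tilde x_0(s).$$
Since $\tilde x_0(\tilde s_0+t)=u_0(t)\cdot y_0$, we have
\begin{equation}
j\,\theta(\tilde s_0+t,\varepsilon)=w(t+\varepsilon)-w(t).
\label{cocycle}
\end{equation}

Let $\eta$ be a geometric generic point of $\tY$. Let $\tW\subseteq\tS\times\Ig$ be the
closure of the point $P(t):=(\tilde s_0+t,\,w(t)\cdot\eta)$. Let $W$ be its image in
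$S\times\CA^\ord$ and write $\dim W=d+1$. Consider the formal flow
$$\psi_\varepsilon(s,\xi):=\big(s+\varepsilon,\ j\theta(s,\varepsilon)\cdot\xi\big).$$
By (\ref{cocycle}), $\psi_\varepsilon(P(t))=P(t+\varepsilon)$. So if a function $f$
vanishes on $\tW$, then so do all the coefficients of $f\circ\psi_\varepsilon$.
Evaluating them on the fibre above $\tilde s_0$, we get
\begin{equation}
(\tilde s_0,\xi)\in\tW\quad\Longrightarrow\quad(\tilde s_0+t,\,w(t)\cdot\xi)\in\tW.
\label{flow}
\end{equation}

This fibre contains $\tY$. Let $\tY'$ be an irreducible component of it which contains
$\tY$. By Krull's principal ideal theorem, applied at each finite level of the tower,
$\dim\tY'=d$. By (\ref{flow}), the variety $X:=[w\cdot\tY']$ lies in the closure of
$W\times_S\Spec L$, which has dimension $d$. By (\ref{dimeq}), $X$ is an irreducible
component of this closure, and $\tY'$ is maximal in the sense of Proposition
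\ref{invariance}. Write $w=\gamma+h$ with $\gamma\in V'(\tY')$ and $h\in H(\tY')$.
Propositions \ref{invariance} and \ref{algebraic} give a normalization
$\Phi:Y_{1,L}\to X^*$.

In particular $X_{\bar L}$ is irreducible. It is a component of a variety defined over
$\bar K$, so it is defined over $\bar K$. Consider the isomorphisms from $Y_{1,\bar K}$
to the normalization of $X^*_{\bar K}$ which respect the class of $\omega^e$ and the
union of the boundary divisors. They form a $\bar K$-scheme of finite type. It has
finitely many points by Lemma \ref{aut}, and $\Phi$ is one of its $\bar L$-points by
Proposition \ref{algebraic}\,(c). So $\Phi$ is defined over $\bar K$.

Let $\sT_1:=\sT(\tY')$ and $\tY'':=\langle\sT_1\cdot\tY\rangle\subseteq\tY'$. We must
check that $\tY''=\tY'$. Let $\eta''$ be a geometric generic point of $\tY''$. We have
$w\cdot\eta=\gamma\cdot(h\cdot\eta)$, and $h\cdot\eta$ lies in $\tY''$. Hence $W$ is
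contained in the closure of the image of $(s_0+t,\gamma\cdot\eta'')$. By Proposition
\ref{algebraic}\,(a), the latter point is algebraic over the compositum of $K$ and
$k(Y'')$. So $d+1\leqslant1+\dim Y''$, and thus $\tY''=\tY'$.

The same identity $w\cdot\eta=\gamma\cdot(h\cdot\eta)$ gives
$\langle w\cdot\tY\rangle\subseteq\langle\gamma\cdot\tY'\rangle$. Conversely,
$\langle\gamma\cdot\tY'\rangle=\langle w\cdot\tY'\rangle$, and this is contained in
$\langle w\cdot\tY\rangle$ by (\ref{flow}).\endProof

To finish the proof of Theorem \ref{thB}, fix $y\in\Ig(k)$ with image $z$, and identify
$\sT$ with $\CA^{/z}$ by $\tau\mapsto\tau\cdot y$. We prove the following statement by
induction on $r$. For any subtorus $\sT'$ and any $w_1,\dots,w_r\in V$, we can write
$$\widetilde Z:=\langle w_r\cdots\langle w_1\cdot\langle\sT'\cdot y\rangle\rangle\cdots\rangle
=\langle\gamma_s\cdots\langle\gamma_1\cdot\langle\sT_0\cdot y\rangle\rangle\cdots\rangle,$$
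where $\sT_0,\gamma_1,\dots,\gamma_s$ satisfy the conditions in the definition of a
special subvariety. By Proposition \ref{formalML}\,(b), the case $\sT'=0$ gives the
theorem.

There is nothing to prove if $r=0$. Otherwise write
$\widetilde Z=\langle w_r\cdot\tY\rangle$ and apply Proposition \ref{curve}. We get
$\widetilde Z=\langle\gamma\cdot\tY'\rangle$, where
$$\tY'=\langle w_{r-1}\cdots\langle w_1\cdot\langle(\sT'+\sT_1)\cdot y\rangle\rangle\cdots\rangle.$$
The induction hypothesis applies to $\tY'$, so we are done if $\widetilde Z=\tY'$.

Suppose that $\widetilde Z\ne\tY'$; in particular $\gamma\ne0$. The morphism $\Phi$ is
defined over the function field of a curve $C$ over $k$. After shrinking $C$, it
extends to a morphism $Y_1\times C\to\CA^*$, where $Y_1$ is a finite cover of $Y'^*$.
Proposition \ref{algebraic}\,(a), applied to the generic point of $\tY'$, shows that
this morphism dominates the closure of the image of $\widetilde Z$. Hence
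$\dim\widetilde Z=\dim\tY'+1$. The same statement applied to $\xi=y$ shows that the
image of $\gamma\cdot y$ lies in $\CA(\bar K)$. So $\gamma$ is an algebraic branch at
$z$, parametrized by a $p$-power root of $t$. We append $\gamma$ to the data attached
to $\tY'$. This completes the induction.

\subsection{Proof of Corollary \ref{corC}}

For (a), suppose that the $S$-integral perfect points are dense in $X$. The ordinary
locus is open and meets $X$, so the ordinary ones are also dense. They lie in finitely
many isogeny classes, as we saw at the beginning of \ref{proofB}. One of these classes
is therefore dense in $X_{\bar K}$, which contradicts Theorem \ref{thA}.

For (b), shrink $S$ so that $X$ extends to a closed subscheme of $\CA\times S$ which is
proper over $S$. By the valuative criterion, every point of $X(K^\perf)$ is then
$S$-integral, and (a) applies.

\end{document}
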